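# Constraint satisfaction problems modulo choiceless reducibility

Claude

*Autonomous unpublished manuscript*

## Introduction

If a finite structure $\mathbb A$ pp-constructs a finite structure $\mathbb B$, then replacing constraints by gadgets reduces $\operatorname{CSP}(\mathbb B)$ to $\operatorname{CSP}(\mathbb A)$. Can a cleverer reduction achieve substantially more? For ordinary reductions this question seems out of reach. Ruling out a polynomial-time reduction from 3-colourability to linear equations would already separate P from NP.

Starke [18] studies the pp-constructability poset. Extending a conjecture of Larose and Tesson [15], he asks whether the complexity of $\operatorname{CSP}(\mathbb A)$ is determined by two kinds of information. The first is whether $\mathbb A$ pp-constructs st-Con and Horn-3SAT. The second is the set
$$\operatorname{Pr}(\mathbb A):=\{p\text{ prime}\mid \mathbb A\text{ pp-constructs }\mathrm{3Lin}_p\}.$$

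We prove, with no complexity assumption, that $\operatorname{Pr}(\mathbb A)$ is a complete invariant for *choiceless* Turing reductions. Such a reduction may build arbitrary auxiliary structures, count, iterate, and ask adaptive oracle queries. It may not make arbitrary choices between indistinguishable objects. Without an oracle and with polynomial cost, this model is choiceless polynomial time with counting, CPT [6, 13].

**Theorem 1.** *Let $\mathbb A$ and $\mathbb B$ be finite structures with finite signatures. Then the following are equivalent.*

1. $\operatorname{Pr}(\mathbb B)\subseteq\operatorname{Pr}(\mathbb A)$.
2. *$\operatorname{CSP}(\mathbb B)$ has a choiceless reduction of polynomial cost to $\operatorname{CSP}(\mathbb A)$.*
3. *$\operatorname{CSP}(\mathbb B)$ has a choiceless reduction of cost $2^{o(n)}$ to $\operatorname{CSP}(\mathbb A)$, where $n$ is the number of variables.*

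So a reduction is either polynomial or, up to the constant in the exponent, no better than trying all assignments.

**Corollary 2.**

1. *Up to choiceless reductions, the finite-domain CSPs form the lattice of finite sets of primes with a top element added.*
2. *Let $\mathbb B$ be $\mathbb K_3$ or $\mathrm{3Lin}_p$. Then $\operatorname{CSP}(\mathbb B)$ has a choiceless reduction of cost $2^{o(n)}$ to $\operatorname{CSP}(\mathbb A)$ if and only if $\mathbb A$ pp-constructs $\mathbb B$.*
3. *Either the complement of $\operatorname{CSP}(\mathbb B)$ is in Datalog, or no choiceless program of cost $2^{o(n)}$ decides $\operatorname{CSP}(\mathbb B)$. In particular, CPT and Datalog solve the same finite-domain CSPs.*

The case $\mathbb B=\mathbb K_3$ of the second item is an unconditional counterpart of the dichotomy of Bulatov and Zhuk [8, 19].

Several earlier results point in this direction.

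- Atserias, Bulatov, and Dawar [1] showed that fixed-point logic with counting cannot solve linear equations. Together with the bounded width theorem [3], this determines the CSPs definable in that logic.
- Grädel and Pakusa [12] separated rank operators of different characteristics in fixed-point logic.
- Dalmau and Opršal [9] began the study of Datalog reductions between CSPs.
- CPT was recently separated from P by a linear-consistency query over $\mathbb F_3$ [16]. The separation has been extended to CPT with rank and witnessed choice [17].
- Zhuk [20] proved that every tractable $\operatorname{CSP}(\mathbb A)$ is solved by local consistency combined with linear equations modulo all primes $p\le|A|$.

### Contributions and Structure

Section 1 collects the algebraic background and defines choiceless reductions.

In Section 2 we show that only the primes in $\operatorname{Pr}(\mathbb A)$ are needed to solve $\operatorname{CSP}(\mathbb A)$. We use two theorems of Zhuk as black boxes, together with the absorption theory of Barto and Kozik. Zhuk's inductive method may also yield this refinement, but our argument does not use it.

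In Section 3 we prove the exponential lower bound in the presence of a CSP oracle. The idea of using Heisenberg symmetries of a charged complex to bound supports is from [16]. Supports go back to [6, 10], and averaging over a group of coprime order is used as in [12]. We add the use of cosystolic expanders and the treatment of arbitrary CSP oracles, which relies on Section 2.

Section 4 combines the two parts.

## 1 Preliminaries

All structures are finite and have a finite relational signature without nullary symbols. We write $\mathbb I[Z]$ for the substructure of $\mathbb I$ induced on $Z$. The elements of an instance are its *variables*, and the tuples in its relations are its *constraints*. The structure $\mathrm{3Lin}_p$ has domain $\mathbb F_p$, the relation $x+y+z=0$, and all singleton relations.

### 1.1 Algebras

We use the following facts from [5]. Pp-constructability is transitive and preserves minor conditions. A structure and its core with constants pp-construct each other. The structure $\mathbb K_3$ pp-constructs every structure. If a core $\mathbb A$ does not pp-construct $\mathbb K_3$, then its idempotent polymorphisms form a Taylor algebra $\mathbf A$.

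In the last case $\mathbb A$ has a cyclic polymorphism of every prime arity $p>|A|$ [2], whereas $\mathrm{3Lin}_p$ has none of arity $p$. Hence either $\mathbb A$ pp-constructs $\mathbb K_3$ and $\operatorname{Pr}(\mathbb A)$ contains all primes, or every prime in $\operatorname{Pr}(\mathbb A)$ is at most the size of the core of $\mathbb A$.

A nonempty subuniverse $B$ *absorbs* an algebra $D$ with respect to a term $t$ if $t$ takes values in $B$ whenever at most one argument lies in $D\setminus B$. An algebra is *absorption-free* if no proper subuniverse absorbs it. Quotients and finite products of absorption-free idempotent algebras are absorption-free. We need two theorems about finite algebras in an idempotent Taylor variety.

- A linked subdirect product of two absorption-free algebras is the full product (the Absorption Theorem [2]).
- Every abelian algebra is affine [4].

**Lemma 1.1.** *Let $\mathbb A$ be a core that does not pp-construct $\mathbb K_3$. Every simple abelian quotient $E$ of a subalgebra of $\mathbf A$ is affine over an $\mathbb F_q$-vector space, for some $q\in\operatorname{Pr}(\mathbb A)$.*

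*Proof.* The algebra $E$ is affine, and by simplicity its group has prime exponent $q$. Its operations preserve $x+y+z=0$ and all singletons, so the preimages of these relations are pp-definable in $\mathbb A$ with constants. Fix $e\neq0$ in $E$ and keep only the singletons $\{ie\}$. A linear retraction onto $\mathbb F_qe$ shows that the resulting structure is homomorphically equivalent to $\mathrm{3Lin}_q$. ∎

The next lemma is well known.

**Lemma 1.2.** *Let $E_1,\dots,E_n$ be finite simple non-abelian absorption-free algebras in an idempotent Taylor variety, and let $R$ be a subdirect product of them. Then every binary projection of $R$ is full or the graph of a bijection, and $R$ is determined by its binary projections.*

*Proof.* The first claim follows from simplicity and the Absorption Theorem. Delete coordinates that are bijective copies of others. It remains to show that $R$ is full if all its binary projections are.

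In a minimal counterexample $n\ge3$ and all proper projections are full. View $R$ as a subdirect product of $E_j$ and $\prod_{i\ne j}E_i$. It is not linked, so by simplicity the $j$-th coordinate is a function of the others.

Fixing the coordinates $4,\dots,n$ now gives the graph of a homomorphism $E_1\times E_2\to E_3$ that is bijective in each argument. Every fibre of this map is the graph of an isomorphism $E_1\to E_2$. Hence the diagonal is a congruence block of $E_1^2$, so $E_1$ is abelian, a contradiction. ∎

### 1.2 Choiceless reductions

Let $\mathrm{FO}(\mathbb A)$ be first-order logic extended by two constructs.

- *Counting:* the formulas $\phi(\boldsymbol x)$ and $\psi(\boldsymbol x)$ are satisfied by equally many tuples $\boldsymbol x$.
- *Oracle:* the structure with universe $\{\boldsymbol x\mid\delta(\boldsymbol x)\}$ and relations defined by formulas $\phi_R(\boldsymbol x_1,\dots,\boldsymbol x_r)$ has a homomorphism to $\mathbb A$.

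In both constructs the formulas may have further free variables, so one formula can ask many queries in parallel.

An *interpretation* $\Theta$ consists of $\mathrm{FO}(\mathbb A)$-formulas defining a nonempty set of tuples, an equivalence relation on this set, and relations on the quotient. We write $\Theta(\mathbb M)$ for the structure so defined in $\mathbb M$.

**Definition 1.3.** A *program with oracle $\mathbb A$* consists of interpretations $\Theta_{\rm init},\Theta_{\rm step}$ and sentences $\psi_{\rm halt},\psi_{\rm accept}$. On input $\mathbb I$ it forms $\Theta_{\rm init}(\mathbb I)$ and applies $\Theta_{\rm step}$ until $\psi_{\rm halt}$ holds. It accepts if $\psi_{\rm accept}$ then holds. The *cost* is the total number of elements of the structures in the run. A *choiceless reduction* of $\operatorname{CSP}(\mathbb B)$ to $\operatorname{CSP}(\mathbb A)$ is such a program that decides $\operatorname{CSP}(\mathbb B)$.

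Programs of polynomial cost without an oracle have the expressive power of CPT [13]. Programs of polynomial cost can also compute nested fixed points with parameters, by storing their stages as relations of bounded arity.

**Observation 1.4.** If $\mathbb A$ pp-constructs $\mathbb B$, then a program of polynomial cost without an oracle carries out the gadget reduction from $\operatorname{CSP}(\mathbb B)$ to $\operatorname{CSP}(\mathbb A)$. Gadget replacement is first-order, and contracting equalities requires one transitive closure (compare [1]). The size of the output is linear in the number of variables and constraints. The same transformation can be applied to queries that depend on parameters.

## 2 Discarding Primes

### 2.1 Pseudo-solutions

Fix a set $\Pi$ of primes and a number $\ell$ that is at least the arity of every relation of $\mathbb A$. In this section $Z$ ranges over the sets of at most $\ell$ variables of an instance $\mathbb I$.

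A *strategy* $H$ assigns to each $Z$ a nonempty set $H(Z)$ of homomorphisms $\mathbb I[Z]\to\m\mathbb A$. We require that for $Z\subseteq Z'$ restriction maps $H(Z')$ onto $H(Z)$. We write $H_x\subseteq A$ for the set of values at a variable $x$, and $H_C$ for the set of tuples at a constraint $C$.

A *$q$-weighting* of $H$ is a family of maps $\lambda_Z\colon H(Z)\to\mathbb F_q$ of total weight $1$, such that $\lambda_Z$ is the marginal of $\lambda_{Z'}$ whenever $Z\subseteq Z'$.**Definition 2.1.** A *pseudo-solution of depth $0$* is a strategy that has a $q$-weighting for every $q\in\Pi$. A *pseudo-solution of depth $i+1$* is a strategy $H$ such that for every $Z$ and $h\in H(Z)$ there is a pseudo-solution $H'\subseteq H$ of depth $i$ with $H'(Z)=\{h\}$. We say that $H'$ is *pinned* at $h$.

Weightings extend by zero. So a pseudo-solution of depth $i+1$ also has depth $i$, and unions of pseudo-solutions of depth $i$ have depth $i$. A homomorphism gives a pseudo-solution of every depth. The goal of this section is the converse.

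**Theorem 2.2.** *Suppose that $\mathbb A$ does not pp-construct $\mathbb K_3$, and let $\Pi=\operatorname{Pr}(\mathbb A)$. For sufficiently large $\ell$, every instance with a pseudo-solution of depth $3|A|$ has a homomorphism to $\mathbb A$.*

**Lemma 2.3.** *Let $H^1,\dots,H^n$ be pseudo-solutions of depth $i$ of $\mathbb I$, and let $\mathbb I'$ be an instance of some $\operatorname{CSP}(\mathbb A')$ with the same variables. Let $\Phi_x\colon H^1_x\times\dots\times H^n_x\to A'$ be maps. Suppose that for all $Z$ and all $h_j\in H^j(Z)$, the map $x\mapsto\Phi_x(h_1(x),\dots,h_n(x))$ is a homomorphism $\mathbb I'[Z]\to\mathbb A'$. Then these homomorphisms form a pseudo-solution of depth $i$ of $\mathbb I'$.*

*Proof.* They form a strategy. For $i=0$, push the product of the weightings forward along $\Phi$. For $i>0$, to pin at $\Phi(h_1,\dots,h_n)$, pin each $H^j$ at $h_j$ and use induction. ∎

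In particular, we may apply polymorphisms to pseudo-solutions. Taking unions, we may also replace every $H(Z)$ by its closure under a given set of idempotent polymorphisms. This preserves both the depth and being pinned. We call the result *closed*.

### 2.2 Words

Fix $r\ge1$. For words $W,W'$ write $W\equiv_pW'$ if every word of length at most $r$ occurs equally often modulo $p$ as a scattered subword of $W$ and of $W'$. Let $Q_p$ be the least power of $p$ exceeding $r$. We use the following properties [7, Sections 3.1 and 3.2].

- The relation $\equiv_p$ is a monoid congruence and is preserved by maps on letters.
- Over a finite alphabet, the quotient by $\equiv_p$ is a finite $p$-group.
- The word $W^{Q_p}$ is $\equiv_p$-equivalent to the empty word.

We need two theorems of Zhuk. The first is restated in our notation.

**Theorem 2.4** (Theorem 1.4 in [20]). *Let $\mathbb W$ have a Maltsev polymorphism and relations of arity at most $\rho$. Let $\ell\ge\rho|W|$, and let $\Pi$ contain all primes up to $|W|$. Then every instance of $\operatorname{CSP}(\mathbb W)$ with a pseudo-solution of depth $1$ has a solution.*

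Zhuk's statement is that the singleton version of the level-$\lfloor|W|/2\rfloor$ affine relaxations modulo these primes solves $\operatorname{CSP}(\mathbb W)$. The weightings of the pinned pseudo-solutions solve these relaxations. So his algorithm never removes a value from $H_x$, and it accepts.

For the second theorem let $\mathbf A$ have $d\ge2$ elements and let $r=\lfloor d/2\rfloor$. Write $W\sim W'$ if the two words have the same length, contain the same letters, and satisfy $W\equiv_pW'$ for all primes $p\le d$. A tuple of words is a *palette tuple* if every letter occurring in it fills one of the words entirely.

**Theorem 2.5** (Corollary 5.32 in [20], as stated in [7, Theorem 3.2]). *Let $\mathbf A$ be an idempotent Taylor algebra, let $m\ge1$, and let $L>1$ be congruent to $1$ modulo all primes $p\le d$. Then $\mathbf A$ has a term $f$ of arity $mL$ such that*
$$f(U_1,\dots,U_m)=f(U_1',\dots,U_m')$$
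*for all palette tuples of words of length $L$ with $U_j\sim U'_j$ for all $j$.*

For a word $W$ of tuples at a constraint $C$ and a variable $x$ of $C$, let $\pi_xW$ be the word of the entries at $x$.

**Lemma 2.6.** *Let $q\in\Pi$, and let $\ell$ be sufficiently large in terms of $\mathbb A$, $q$, and $r$. Let $H$ be a pseudo-solution of depth $1$. Then for every variable or constraint $v$ there is a word $W_v$ over $H_v$ of length $1$ modulo $Q_q$, such that $\pi_xW_C\equiv_qW_x$ whenever $x$ occurs in $C$.*

*Proof.* Let $G$ be the $q$-group $A^*/{\equiv_q}$. Consider a nonempty $R\subseteq A^k$, where $k$ is at most the maximal arity of $\mathbb A$. Let $R^\sharp\subseteq G^k$ consist of the tuples of classes of the $k$ projections of the words over $R$ of length $1$ modulo $Q_q$. Since $y^{-1}=y^{Q_q-1}$ in $G$, this relation is preserved by $xy^{-1}z$. Let $\mathbb W$ be the structure on $G$ with all these relations.

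Let $\mathbb I^\sharp$ be the instance that imposes $H_C^\sharp$ on the variables of each constraint $C$, and $H_x^\sharp$ on each variable $x$. A solution of $\mathbb I^\sharp$ provides the required words.

Viewing letters as one-letter words turns $H$ into a pseudo-solution of depth $1$ of $\mathbb I^\sharp$. Close it, and all its pinned pseudo-solutions, under $xy^{-1}z$. Then all sets of partial solutions are cosets of $q$-groups, and restriction maps have fibres of equal size. The uniform distributions are therefore $p$-weightings for every prime $p\ne q$. Hence Theorem 2.4 applies. ∎

### 2.3 Three Ways to Shrink a Pseudo-solution

In this subsection $\mathbb A$ is a core with $d\ge2$ elements that does not pp-construct $\mathbb K_3$, and $\Pi=\operatorname{Pr}(\mathbb A)$. Let $H$ be a pseudo-solution of depth $i\ge2$ that is closed under the operations of $\mathbf A$.

A *reduction* of $H$ is a closed pseudo-solution $H'$ of depth $i-1$ with $H'_x\subseteq H_x$ for all $x$. It *shrinks* $x$ if $H'_x\ne H_x$. Each of our reductions shrinks all variables of a certain kind at once. This is why a bounded depth suffices.

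**Lemma 2.7.** *Let $1\le\mu\le\ell$, and let $B_x$ be a subuniverse of $H_x$ for every $x$. Suppose the following.*

- (a) *For every $Z$ with $|Z|\le\mu$, some $h\in H(Z)$ satisfies $h(x)\in B_x$ for all $x\in Z$.*
- (b) *Let $R$ be a subdirect product of algebras $H_x$, repetitions allowed. If any $\mu$ coordinates can simultaneously take values in the respective sets $B_x$, then so can all coordinates.*

*Then $H$ has a reduction $H'$ with $H'_x\subseteq B_x$ for all $x$.*

*Proof.* Choose a pseudo-solution of depth $i-1$ inside $H$ pinned at $h$, for every $h\in H(Z)$ with $|Z|\le\mu$. Call these $H^1,\dots,H^n$. Let $\Omega$ be the set of pairs $(x,\boldsymbol a)$ with $\boldsymbol a\in H^1_x\times\dots\times H^n_x$. Let $R\le\prod_{(x,\boldsymbol a)\in\Omega}H_x$ be generated by the $n$ tuples $u_j\colon(x,\boldsymbol a)\mapsto a_j$.

Pins at single variables show that $R$ is subdirect. By (a), for any $\mu$ coordinates some $u_j$ lies in the sets $B_x$ at these coordinates. By (b), some $t(u_1,\dots,u_n)$ lies in the sets $B_x$ at all coordinates. Take the closure of $t(H^1,\dots,H^n)$. ∎

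**Lemma 2.8.** *For $\ell$ sufficiently large in terms of $\mathbb A$, some reduction shrinks every $x$ for which $H_x$ is not absorption-free.*

*Proof.* By composing terms we find one term $t$, of arity $\mu+1\ge3$, that witnesses every absorption between subalgebras of $\mathbf A$. Assume $\ell>d\mu$.

Condition (b) holds for any choice of absorbing subuniverses $B_x$. Indeed, consider a minimal set of coordinates that cannot simultaneously lie in the sets $B_x$. It has more than $\mu$ elements. Take $\mu+1$ tuples, each failing at only one of these coordinates, a different one for each tuple. Applying $t$ gives a contradiction.

We choose the $B_x$ one variable at a time, maintaining (a). Let $x$ be the next variable. For a set $Z$ of fewer than $\mu$ earlier variables put
$$D_Z:=\{h(x)\mid h\in H(Z\cup\{x\})\text{ and }h(y)\in B_y\text{ for all }y\in Z\}.$$
This set absorbs $H_x$ with respect to $t$, because every value in $H_x$ extends to an element of $H(Z\cup\{x\})$.

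The intersection $D$ of all the $D_Z$ is already the intersection of at most $d$ of them. These involve a set $Z'$ of at most $d\mu$ earlier variables. By (a) and (b), some element of $H(Z')$ lies in all the $B_y$. Extending it to $x$ shows that $D\neq\emptyset$.

If $D\ne H_x$, put $B_x:=D$. Otherwise let $B_x$ be a proper absorbing subuniverse if there is one, and $H_x$ if there is none. In both cases (a) is maintained. Now apply Lemma 2.7. ∎

**Lemma 2.9.** *For $\ell\ge3$, some reduction shrinks every $x$ for which $H_x$ has a simple non-abelian absorption-free quotient $E_x$.*

*Proof.* For two such variables, the image of $H(\{x,y\})$ in $E_x\times E_y$ is full or a bijection, by Lemma 1.2. In the second case call $x$ and $y$ *linked*. Looking at $H(\{x,y,z\})$ shows that being linked is an equivalence relation and that the bijections compose consistently.

In each class choose an element of one $E_x$ and transport it to the other members. Let $B_x$ be the preimage of the chosen element in $H_x$. For all other variables put $B_x:=H_x$. Then (a) holds for $\mu=2$, and (b) follows from Lemma 1.2. Now apply Lemma 2.7. ∎

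**Lemma 2.10.** *For $\ell$ sufficiently large in terms of $\mathbb A$, some reduction shrinks every $x$ for which $H_x$ has a simple abelian quotient.*

*Proof.* Let $r=\lfloor d/2\rfloor$. Let $Q'$ be the product of the $Q_q$ with $q\in\Pi$, let $Q''$ be the product of the $Q_p$ over the remaining primes $p\le d$, and let $Q=Q'Q''$.

For every variable $x$ and every $a\in H_x$, choose a pseudo-solution of depth $i-1$ inside $H$ pinned at $x\mapsto a$. Call these $H^1,\dots,H^m$. Lemma 2.6 gives words $W^{j,q}_v$ over $H^j_v$ for all $q\in\Pi$.

*Definition of the reduction.* Choose $e_q\geq 1$ with $e_q\equiv1\pmod{Q_q}$ and $e_q\equiv0\pmod{Q/Q_q}$. Let $V^j_v$ be the concatenation of the words $(W_v^{j,q})^{e_q}$ for $q\in\Pi$, followed by $Q$-th powers of letters from $H^j_v$. Its length is $1$ modulo $Q'$ and $0$ modulo $Q''$. We can therefore choose the padding so that $V^j_v$ contains every letter of $H^j_v$ and all the $V^j_v$ have the same length.

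Choose $1\le\beta\le Q$ with $\beta\equiv0\pmod{Q'}$ and $\beta\equiv1\pmod{Q''}$, and put $\Lambda:=\beta+QQ''$. For $c\in H^j_v$ define
$$U^j_v(c):=V^j_v\,c^{\Lambda}.$$
These words have a common length $L\equiv1\pmod Q$. Take $f$ from Theorem 2.5 and define
$$\Phi_x(c_1,\dots,c_m):=f\big(U^1_x(c_1),\dots,U^m_x(c_m)\big)\in H_x .$$

Let $x$ occur in $C$ and let $c\in H^j_C$. We claim that $\pi_xU^j_C(c)\sim U^j_x(\pi_xc)$. Both words have length $L$ and set of letters $H^j_x$. Modulo $q\in\Pi$ we have $V^j_v\equiv_qW_v^{j,q}$. Modulo the other primes up to $d$, the word $V^j_v$ is equivalent to the empty word. This proves the claim.

All tuples of words at $x$ are palette tuples, because for each $a\in H_x$ some $H^j_x$ equals $\{a\}$. Now apply $f$ to the words $U^j_C(c_j)$. The result is a tuple in the relation of $C$, and by the claim its entry at each $x$ is the corresponding value of $\Phi_x$. By Lemma 2.3, the closure of the image of $\Phi$ is a reduction.

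*The reduction shrinks $x$.* Let $E$ be a simple abelian quotient of $H_x$. By Lemma 1.1, the term $f$ acts on $E$ as an affine operation on an $\mathbb F_q$-vector space with $q\in\Pi$. It suffices to show that the image of $\Phi_x(c_1,\dots,c_m)$ in $E$ does not change when one argument $c_j=a$ is replaced by $c\in H^j_x$.

Let $J$ be a set of positions in the final segment $a^\Lambda$ of the $j$-th word. Let $D(J)\in E$ be the change in the value of $f$ when $a$ is replaced by $c$ at these positions. Then $D$ is additive on disjoint unions. Moreover, $D(J)=D(J')$ whenever the resulting segments are equivalent modulo all primes up to $d$. This holds by Theorem 2.5, since the replacement affects neither the set of letters nor the palette condition.

Put $J_s:=\{sQ+1,\dots,sQ+\beta\}$ for $0\le s<Q''$.

- Each $J_s$ gives a segment equivalent to $c^\beta$. So all the $D(J_s)$ equal one element $\gamma$.
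- The union of the $J_s$ gives the segment $(c^\beta a^{Q-\beta})^{Q''}a^\beta$, which is equivalent to $a^\Lambda$. For the primes in $\Pi$ this holds because $Q'$ divides $\beta$ and $Q$. For the others it holds because of the exponent $Q''$. Hence $Q''\gamma=0$, and $\gamma=0$ since $q\nmid Q''$.
- The complement of $J_0$ gives the segment $a^\beta c^{QQ''}$, which is also equivalent to $a^\Lambda$. So its change is $0$.

Adding the changes for $J_0$ and its complement, we see that replacing the whole segment has no effect in $E$. Thus the image of $\Phi_x$ lies in one class of a proper congruence, and this class is a subuniverse. ∎

*Proof of Theorem 2.2.* By Lemma 2.3 we may retract to the core of $\mathbb A$ and take the closure of the pseudo-solution. A one-element core needs no argument. Otherwise apply Lemmata 2.8, 2.9, and 2.10 in turn.

Suppose that $|H_x|>1$ and that the first step does not shrink $x$. Then $H_x$ is absorption-free, and so are its simple quotients. Hence the second or the third step shrinks $x$.

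After $d-1$ such rounds every $H_x$ is a singleton. Each round uses up three units of depth. The remaining values form a homomorphism. ∎

## 3 Twisted Instances

Fix a prime $p$ and a structure $\mathbb A$ with $p\notin\operatorname{Pr}(\mathbb A)$. In particular, $\mathbb A$ does not pp-construct $\mathbb K_3$. We construct a satisfiable and an unsatisfiable linear system over $\mathbb F_p$ that no program with oracle $\mathbb A$ can tell apart cheaply.

### 3.1 The Instances

For a simplicial complex with vertices $V$, oriented edges $E$, and oriented triangles $F$, we write $[v:e]$ and $[e:f]$ for the incidence signs. We write $\partial$ and $\delta$ for boundary and coboundary, and $|\chi|$ for the size of the support of $\chi$.

The 2-skeleta of suitable Ramanujan complexes are cosystolic expanders with constants that do not depend on the coefficient group [14, 11]. Since their degrees are bounded, this can be stated without weights as follows.

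**Theorem 3.1** ([14, 11]). *There are $\Delta\in\mathbb N$, $\eta\in(0,1]$, and, for infinitely many $n$, a connected two-dimensional complex with $n$ vertices of degree at most $\Delta$, such that for every finite abelian group $\Gamma$:*

- (X1) *at least $\eta|U|$ edges leave any set $U$ of at most $n/2$ vertices;*
- (X2) *for every $\chi\colon E\to\Gamma$ there is a cocycle $z$ with $\eta|\chi-z|\le|\delta\chi|$;*
- (X3) *every cocycle $z\colon E\to\Gamma$ with $|z|<\eta n$ is a coboundary.*

Let $\mathbb L$ be the structure on $\mathbb F_p$ with the relation $x'=x+1$ and all relations $\pm x_1\pm\dots\pm x_k=0$ for $k\le\Delta$. It is pp-definable in $\mathrm{3Lin}_p$.

Fix a complex as in Theorem 3.1 with $n$ large. For an edge $e$, let $F(e)$ be the set of triangles containing $e$. For $b\in\mathbb F_p^V$ we define an instance $\mathbb I_b$ of $\operatorname{CSP}(\mathbb L)$. Its variables are the triples $(e,y,\alpha)$ with $e\in E$, $y\in\mathbb F_p$, and $\alpha\in\mathbb F_p^{F(e)}$. Writing $X$ for the sought assignment, the constraints are the following.

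- $X(e,y+1,\alpha)=X(e,y,\alpha)+1$ for all $e$, $y$, and $\alpha$.
- $\sum_{e\ni v}[v:e]\,X(e,y_e,\alpha_e)=0$ for every vertex $v$ and every family $(y_e,\alpha_e)_{e\ni v}$ such that the $\alpha_e$ agree on common triangles and $\sum_{e\ni v}[v:e]\,y_e=b_v$.

There are $O(n)$ variables and constraints. The instance $\mathbb I_0$ is solved by $X(e,y,\alpha)=y$.

From now on let $b$ be the indicator function of one vertex. A solution of $\mathbb I_b$ would satisfy $X(e,y,0)=y+c_e$ for some $c\in\mathbb F_p^E$, and hence $b+\partial c=0$. Summing over all vertices gives $1=0$. So $\mathbb I_b$ has no solution.

### 3.2 Supports

Let $K:=\partial(\mathbb F_p^F)\le\mathbb F_p^E$. For $g\in K$ and $u,w\in\mathbb F_p^F$ define
$$\begin{aligned}
\kappa_g(e,y,\alpha)&:=(e,\;y+g_e,\;\alpha),\\
\sigma_u(e,y,\alpha)&:=\Big(e,\;y+\sum_{f\in F(e)}[e:f]\,u_f\alpha_f,\;\alpha\Big),\\
\tau_w(e,y,\alpha)&:=(e,\;y,\;\alpha+w|_{F(e)}).
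\end{aligned}$$
These maps are automorphisms of $\mathbb I_0$. For $\kappa_g$ and $\sigma_u$ this follows from $\partial\partial=0$, using in the second case that the $\alpha_e$ agree on common triangles. Direct calculation gives
$$\sigma_u\tau_w=\tau_w\sigma_u\kappa_{\partial(uw)},\tag{$*$}$$
where $uw$ is the pointwise product.

The group generated by these maps acts by automorphisms on every structure $\mathbb M$ obtained from $\mathbb I_0$ by a sequence of interpretations. We write $gm$ for the action of $\kappa_g$ on $m\in M$. A set $S\subseteq E$ *supports* $m$ if $gm=m$ for all $g\in K$ with $g|_S=0$. Since $K$ is abelian, all elements of a $K$-orbit have the same supports.

**Lemma 3.2.** *If $|M|\le2^k$, then every $m\in M$ has a support of size at most $4k/\eta$.*

*Proof.* The subspaces $U:=\{u\mid\sigma_um=m\}$ and $W:=\{w\mid\tau_wm=m\}$ have codimension at most $k$. By $(*)$, the stabiliser $K_m\le K$ contains $\partial(uw)$ for all $u\in U$ and $w\in W$.

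Let $\chi\in\mathbb F_p^E$ be orthogonal to $K_m$. Then the bilinear form $\sum_f(\delta\chi)_fu_fw_f$ vanishes on $U\times W$. Its rank is $|\delta\chi|$, so $|\delta\chi|\le2k$.

These vectors $\delta\chi$ form a linear space. A random element of it is nonzero with probability at least $1/2$ at each triangle in the union of their supports. Hence this union has at most $4k$ elements.

Combine a basis $\chi_1,\dots,\chi_a$ of $K_m^\perp$ into one cochain $\boldsymbol\chi$ with values in $\mathbb F_p^a$. Then $|\delta\boldsymbol\chi|\le4k$. By (X2), it agrees with a cocycle outside a set $S$ of at most $4k/\eta$ edges. Cocycles are orthogonal to $K$. So every $g\in K$ with $g|_S=0$ is orthogonal to all the $\chi_j$ and lies in $K_m$. ∎

### 3.3 Twists

Call $S\subseteq E$ *small* if $|S|<\eta n/4$. Delete a small set $S$ from the graph $(V,E)$. By (X1), the components with at most $n/2$ vertices contain at most $2|S|/\eta<n/2$ vertices in total. So there is a unique *giant* component with more than $n/2$ vertices. Define
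$$T(S):=\{g|_S\mid g\in\mathbb F_p^E,\ \partial g-b\text{ vanishes outside the giant component}\}.$$

**Lemma 3.3.** *For small $S$, the set $T(S)$ is a coset of $K|_S$. For small $S\subseteq S'$, restriction maps $T(S')$ onto $T(S)$.*

*Proof.* A path from the giant component to the support of $b$ shows that $T(S)\ne\emptyset$. The set is invariant under adding elements of $K$.

Let $g$ and $g'$ be as in the definition. Then $\partial(g-g')$ has sum zero and is supported in the giant component. So it is the boundary of a chain that avoids $S$, and hence $g-g'$ agrees on $S$ with a cycle.

A vector supported on $S$ and orthogonal to $K$ is a cocycle. By (X3) it is a coboundary, so it is orthogonal to all cycles. Therefore the cycles have the same restriction to $S$ as $K$. This proves the first claim.

The giant component for $S'$ is contained in the one for $S$. So restriction maps $T(S')$ into $T(S)$, and it is onto by the first claim. ∎

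**Definition 3.4.** Let $K$ act by automorphisms on $\mathbb M$. A *twist of width $s$* from $\mathbb M$ to $\mathbb M'$ consists of

- supports $S(m)$ of size at most $s$ that are constant on $K$-orbits, and
- elements $t*m\in M'$, for all small $S\supseteq S(m)$ and all $t\in T(S)$,

such that the following hold.

- (T1) The element $t*m$ depends only on $m$ and $t|_{S(m)}$, and $(t+g|_S)*m=t*gm$ for $g\in K$.
- (T2) Every element of $\mathbb M'$ has the form $t*m$.
- (T3) For each $t$, the partial map $m\mapsto t*m$ preserves and reflects atomic formulas, including equality.

There is a twist of width $1$ from $\mathbb I_0$ to $\mathbb I_b$, given by $S(e,y,\alpha):=\{e\}$ and $t*(e,y,\alpha):=(e,y+t_e,\alpha)$. For (T3), note that if $S$ contains all edges at $v$, then $v$ is outside the giant component. So $\sum_e[v:e]t_e=b_v$ for all $t\in T(S)$.

Suppose that $2s<\eta n/4$ and $t*m=t'*m'$. Extend $t|_{S(m)}$ and $t'|_{S(m')}$ to $S(m)\cup S(m')$. By Lemma 3.3 the extensions differ by an element of $K$. So (T1) and (T3) show that $m$ and $m'$ lie in the same orbit.

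Consequently $M'$ is partitioned into sets $O'$, one for each $K$-orbit $O$ of $M$, and every applicable $t$ maps $O$ bijectively onto $O'$. We put $S(t*m):=S(m)$. For a tuple, $S(\boldsymbol m)$ denotes the union of the supports of its entries.

The next lemma is the place where we use $p\notin\operatorname{Pr}(\mathbb A)$. Take $\ell$ from Theorem 2.2.

**Lemma 3.5.** *Let $\mathbb J$ be an instance of $\operatorname{CSP}(\mathbb A)$ in which each variable $z$ has an associated set $S(z)$ of at most $s$ edges. Let $t_0\in T(S_0)$, where $|S_0|+(3|A|+1)\ell s<\eta n/4$. Suppose that for every small $S\supseteq S_0$ and every $t\in T(S)$ extending $t_0$ we have a homomorphism*
$$h_t\colon\mathbb J[\{z\mid S(z)\subseteq S\}]\to\mathbb A,$$
*and that these homomorphisms are compatible with restriction of $t$. Then $\mathbb J\to\mathbb A$.*

*Proof.* We show by induction on $i$ that, if $|S_0|+(i+1)\ell s<\eta n/4$, then
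$$H(Z):=\{h_t|_Z\mid t\in T(S_0\cup S(Z))\text{ extends }t_0\}$$
is a pseudo-solution of depth $i$ for $\Pi=\operatorname{Pr}(\mathbb A)$. Here $S(Z)$ is the union of the $S(z)$ with $z\in Z$.

By Lemma 3.3, the extensions of $t_0$ form an orbit of the $p$-group $\{g\in K\mid g|_{S_0}=0\}$. Restriction maps between these orbits are onto and have fibres of equal size. So $H$ is a strategy. The uniform distributions on the orbits push forward to a $q$-weighting for every $q\ne p$. This settles depth $0$.

To pin at $h_t|_Z$, replace $(S_0,t_0)$ by $(S_0\cup S(Z),t)$ and use the induction hypothesis. Theorem 2.2 now gives the claim. ∎

**Lemma 3.6.** *For every $\mathrm{FO}(\mathbb A)$-formula $\psi$ there is a constant $c$ with the following property. For every twist of width $s$ with $cs<n$, every tuple $\boldsymbol m$, and every $t\in T(S(\boldsymbol m))$,*
$$\mathbb M\models\psi(\boldsymbol m)\quad\text{if and only if}\quad\mathbb M'\models\psi(t*\boldsymbol m).$$

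*Proof.* We use induction on $\psi$, choosing $c$ so large that all edge sets that occur are small. Atomic formulas are covered by (T3), and Boolean connectives are immediate.

For existential quantification and counting, partition the quantified tuples into products $O_1\times\dots\times O_k$ of orbits. For each product choose an extension $t'$ of $t$ to the supports of these orbits. Then $t'$ maps the product bijectively onto $O'_1\times\dots\times O'_k$. By induction this bijection respects the subformulas. So each subformula has equally many satisfying tuples in the two structures.

For the oracle, let $\mathbb J$ and $\mathbb J'$ be the queries defined with parameters $\boldsymbol m$ and $t*\boldsymbol m$, respectively. Let $t'\in T(S)$ extend $t$, with $S$ small. By induction, $t'$ induces an isomorphism between the substructures of $\mathbb J$ and $\mathbb J'$ on the tuples $\boldsymbol z$ with $S(\boldsymbol z)\subseteq S$. These isomorphisms are compatible with restriction of $t'$.

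Suppose that one of the two queries maps to $\mathbb A$. Composing with these isomorphisms or their inverses, we see that the other query satisfies the hypothesis of Lemma 3.5. So it maps to $\mathbb A$ as well. ∎

**Theorem 3.7.** *For every finite set of $\mathrm{FO}(\mathbb A)$-interpretations and sentences there is an $\varepsilon>0$ such that the following holds for all sufficiently large complexes from Theorem 3.1. Let $\mathbb M_0=\mathbb I_0,\mathbb M_1,\dots,\mathbb M_j$ be obtained by successively applying interpretations from the set. Suppose that all these structures have at most $2^{\varepsilon n}$ elements. Then the same interpretations can be applied to $\mathbb I_b$, and the resulting structure agrees with $\mathbb M_j$ on all sentences in the set.*

*Proof.* Put $s:=4\varepsilon n/\eta$. Choose $\varepsilon$ so small that Lemma 3.6 applies to all formulas considered below and all edge sets that occur are small. It suffices to show that if there is a twist of width $s$ from $\mathbb M=\mathbb M_k$ to $\mathbb M'$, then there is one from $\mathbb M_{k+1}=\Theta(\mathbb M)$ to $\Theta(\mathbb M')$.

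That $\Theta$ defines an equivalence relation on a nonempty set is expressed by a sentence. So $\Theta(\mathbb M')$ is defined.

By Lemma 3.2, we can choose supports $S'([\boldsymbol m])$ of size at most $s$ for the classes $[\boldsymbol m]$ in $\Theta(\mathbb M)$, constant on orbits. For $t\in T(S'([\boldsymbol m]))$ define
$$t*[\boldsymbol m]:=[t'*\boldsymbol m],$$
where $t'$ is any extension of $t$ to $S'([\boldsymbol m])\cup S(\boldsymbol m)$.

Two such extensions differ by some $g\in K$ that vanishes on $S'([\boldsymbol m])$. Then $g\boldsymbol m$ is equivalent to $\boldsymbol m$. By (T1) and Lemma 3.6, the class $[t'*\boldsymbol m]$ therefore does not depend on $t'$. Extending $t$ to the supports of two representatives shows in the same way that it does not depend on $\boldsymbol m$.

Property (T1) is inherited. Property (T2) holds because every tuple of $\mathbb M'$ has the form $t'*\boldsymbol m$. For (T3), extend $t$ to the supports of representatives of the classes involved. Then apply Lemma 3.6 to the formulas that define the equivalence and the relations of the quotient. ∎

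The width does not grow with the number of steps, because Lemma 3.2 provides new supports at every stage.

## 4 Proof of the Main Result

*Proof of Theorem 1.* $(1)\Rightarrow(2)$. If $\mathbb A$ pp-constructs $\mathbb K_3$, then it pp-constructs $\mathbb B$, and we use Observation 1.4.

Otherwise $\operatorname{Pr}(\mathbb A)$ is finite, and hence so is $\operatorname{Pr}(\mathbb B)$. Thus $\mathbb B$ does not pp-construct $\mathbb K_3$. By Theorem 2.2 it suffices to test for a pseudo-solution of depth $3|B|$ with $\Pi=\operatorname{Pr}(\mathbb B)$. We describe by induction on $i$ how to test whether a given family of partial homomorphisms contains a pseudo-solution of depth $i$. Partial homomorphisms are indexed by tuples of variables and values, so the family is a relation of bounded arity.

For depth $0$, compute the largest strategy in the family by a fixed point, and reject if there is none. The existence of a $q$-weighting is a system of linear equations over $\mathbb F_q$, each with a bounded number of terms. It can be written in first-order logic as an instance of $\operatorname{CSP}(\mathrm{3Lin}_q)$. Since $q\in\operatorname{Pr}(\mathbb A)$, Observation 1.4 turns it into a query to $\mathbb A$.

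For depth $i+1$, run the test for depth $i$ in parallel for all $Z$ and $h$, with the set at $Z$ restricted to $\{h\}$. Delete those $h$ that fail, and repeat until nothing changes. No element of a pseudo-solution of depth $i+1$ contained in the family is ever deleted. A nonempty fixed point is itself such a pseudo-solution.

This is a bounded nesting of fixed points with a bounded number of parameters, so the cost is polynomial.

$(2)\Rightarrow(3)$ is clear.

$(3)\Rightarrow(1)$. Suppose that $p\in\operatorname{Pr}(\mathbb B)\setminus\operatorname{Pr}(\mathbb A)$. Then $\mathbb B$ pp-constructs $\mathbb L$. Run the gadget reduction from $\operatorname{CSP}(\mathbb L)$ to $\operatorname{CSP}(\mathbb B)$, followed by the assumed reduction to $\operatorname{CSP}(\mathbb A)$. This decides $\operatorname{CSP}(\mathbb L)$.

On $\mathbb I_0$ the first part has polynomial cost and produces an instance with $O(n)$ variables. So all structures in the run have $2^{o(n)}$ elements. By Theorem 3.7, for large $n$ the run on $\mathbb I_b$ applies the same interpretations, halts at the same step, and gives the same answer. But $\mathbb I_0$ is satisfiable and $\mathbb I_b$ is not, a contradiction. ∎

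*Proof of Corollary 2.* Let $N$ be square-free, and consider the structure on $\mathbb Z_N$ with the relation $x+y+z=0$ and all singletons. It pp-constructs $\mathrm{3Lin}_p$ for $p\mid N$, and it has a cyclic polymorphism of arity $p$ for $p\nmid N$. So every finite set of primes occurs as $\operatorname{Pr}(\mathbb A)$. The only other possible value is the set of all primes. This proves the first item.

The second item follows because $\operatorname{Pr}(\mathrm{3Lin}_p)=\{p\}$, and because $\operatorname{Pr}(\mathbb A)$ contains all primes exactly when $\mathbb A$ pp-constructs $\mathbb K_3$.

For the third item, let $\mathbb A$ be the one-element loop. The complement of $\operatorname{CSP}(\mathbb B)$ is in Datalog exactly when $\operatorname{Pr}(\mathbb B)=\emptyset$ [3]. ∎

## 5 Concluding Remarks and Directions for Further Research

Theorem 1 describes a quotient of the pp-constructability poset completely. It does not separate ordinary complexity classes, since the lower bound depends on the symmetries of the input. It also says nothing about the distinction between L, NL, and P in the Larose–Tesson Conjecture, because CPT solves all CSPs in Datalog. Seeing that distinction requires a bound on the number of steps as well as on the cost.

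**Problem 5.1.** Suppose that $\operatorname{CSP}(\text{Horn-3SAT})$ has a choiceless reduction to $\operatorname{CSP}(\mathbb A)$ with polynomial cost and polylogarithmically many steps. Does $\mathbb A$ pp-construct Horn-3SAT?

**Problem 5.2.** Suppose that $\operatorname{CSP}(\text{st-Con})$ has a choiceless reduction to $\operatorname{CSP}(\mathbb A)$ with a constant number of steps. Does $\mathbb A$ pp-construct st-Con?
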